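\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=3cm]{geometry}
\usepackage{tikz-cd}
\usepackage{hyperref}
\theoremstyle{definition}
\newtheorem{context}{\indent}[section]
\numberwithin{equation}{context}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qb}{\overline{\mathbb{Q}}_\ell}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\XS}{\overline{X}_S}

\title{\large\bf On de Jong's conjecture and integral Hecke algebras\\ of function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

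\begin{document}
\maketitle

\begin{abstract}
Let $Y$ be a normal variety over a finite field of characteristic $p$, and let $\ell\neq p$ be a prime. De Jong conjectured that every continuous representation of $\pi_1(Y)$ over a local field of characteristic $\ell$ has finite geometric monodromy. This is known in rank at most two and for odd $\ell$. We prove it in every rank and for every $\ell$, including $\ell=2$. We deduce it from an automorphy theorem for unramified representations over arbitrary complete noetherian local rings with finite residue field, which assumes neither irreducibility nor the existence of a lift. As an application, we compare Frobenius-fixed deformation rings with integral Hecke algebras.
\end{abstract}

\tableofcontents

\section{Introduction and main results}

\begin{context}\label{problem}
{\it The problem.}\;--- Let $k=\mathbb{F}_q$ have characteristic $p$, and let $\kappa$ be a finite field of characteristic $\ell\neq p$. For a $k$-scheme $Y$ write $\overline{Y}=Y\otimes_k\overline{k}$. The following conjecture is stated in \cite{dJ}.

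\smallskip
{\sc Conjecture} (de Jong).\;--- {\it Let $Y$ be a normal geometrically connected variety over $k$, and let $\rho:\pi_1(Y)\to\GL_n(\kappa((t)))$ be a continuous representation. Then $\rho(\pi_1(\overline{Y}))$ is finite.}

\smallskip
De Jong proved this for $n\leq 2$. B\"ockle and Khare \cite{BoK} treated further cases, under hypotheses on the residual representation. Gaitsgory \cite{Ga} proved it for all $n$ when $\ell\neq2$, by a geometric construction of Hecke eigensheaves in characteristic $\ell$. We know of no proof for $\ell=2$ and $n\geq3$. Our aim is to give a proof which is the same for all $\ell$.
\end{context}

\begin{context}\label{analysis}
{\it First analysis.}\;--- The conjecture reduces to the case of a smooth projective curve. There it suffices to find an automorphic eigenform whose Hecke eigenvalues are given by $\rho$. Over $\Qb$ such a form comes from the converse theorem, in which a candidate function is tested against cuspidal eigenforms on $\GL_{n-1}$.

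In characteristic $\ell$ the eigenforms are too few for this test. For instance, on a ray class group $C$ of $\ell$-power order the only eigenforms are the constants, whereas the group ring of $C$ still detects every function on $C$. We therefore need the Galois side of a whole integral Hecke algebra, and not just of its points.

Li \cite{Li} solves a problem of this shape for finite reductive groups. He compares the endomorphism algebra of a Gelfand--Graev representation with a Frobenius-fixed scheme on the dual side. The comparison is first made in characteristic zero. It is then descended to integral coefficients by a lemma of Bonnaf\'e and Kessar \cite{BK}: an order which is self-dual for a symmetrizing form cannot be enlarged while the form stays integral.

Our argument for curves has a similar descent step. We cut out a lattice $M$ of forms on $\GL_{n-1}$ by a block of a finite general linear group. Three things then happen.
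\begin{itemize}
\item The lattice $M$ detects, over any coefficient ring, the functions that we have to test (\S\,\ref{duality}).
\item The lemma on symmetrizing forms, applied to the trace form, descends Lafforgue's Galois representations to a single sheaf $\sigma$ over the Hecke algebra $\sE$ of $M$ (\S\,\ref{sheaf}). The trace formula can then be applied to $\rho\otimes\sigma$.
\item The symmetrizing form of the finite Gelfand--Graev algebra takes a unit value on the block. This keeps the resulting eigenform nonzero modulo $\ell$ (\S\,\ref{test-vector}).
\end{itemize}
\end{context}

\begin{context}\label{results}
{\sc Main results.}\;--- {\it Let $\ell\neq p$ be any prime. We use the notation of \S\,\ref{notation}; in particular $X$ is a smooth projective curve and $x_0$ is an auxiliary place.
\begin{enumerate}[\normalfont(a)]
\item {\normalfont[see \S\,\ref{automorphy}]} Let $A$ be a coefficient ring and let $\rho:\pi_1(X)\to\GL_n(A)$ be any continuous representation. There are an open subgroup $K_0\subset K_{x_0}$ and a function
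\[
f:G(F)\backslash G(\A)/K_0K^{x_0}\longrightarrow A
\]
which takes a unit value and which, at every $x\neq x_0$, is a Hecke eigenfunction with Satake parameter $\rho(\Fr_x)$.
\item {\normalfont[see \S\,\ref{deJong}]} De Jong's conjecture is true.
\item {\normalfont[see \S\,\ref{B-finite}]} Let $Y$ be a smooth geometrically connected curve over $k$, and let $\overline\rho:\pi_1(Y)\to\GL_n(\kappa)$ be absolutely irreducible on $\pi_1(\overline Y)$. The ring $\sB$ of Frobenius-fixed deformations of $\overline\rho|_{\pi_1(\overline Y)}$ is a finite flat complete intersection over $\cO$, and $\overline\rho$ is the reduction of the representation attached to a cuspidal automorphic representation.
\item {\normalfont[see \S\,\ref{R=T}]} If $Y=X$ in (c), then the deformation ring of $\overline\rho$, with fixed determinant on one lift of Frobenius, is the corresponding local Hecke algebra. The localized lattice of unramified cusp forms is free of rank one over it.
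\end{enumerate}}

Part (b) is the main result. Part (a) does not seem to be available in this generality for any $\ell$. Part (c) follows from (b) by the method of \cite{dJ}, and was known in this way for odd $\ell\nmid n$.
\end{context}

\begin{context}\label{motivation}
{\it Motivation and earlier work.}\;--- De Jong introduced his conjecture in order to obtain the finiteness of deformation rings, as in (c). Drinfeld \cite{Dr} showed that it implies Kashiwara's conjecture on semisimple perverse sheaves.

Several of our ingredients come from elsewhere. Deducing finiteness from the existence of an eigenform is de Jong's strategy. The two Fourier series of \S\,\ref{Fourier}, and the passage to a congruence subgroup in \S\,\ref{automorphy}, belong to the converse theorem of Cogdell and Piatetski-Shapiro \cite{CPS}; see also \cite[App.\,B]{Laf}. The necessity of twisting by non-reduced families in characteristic $\ell$ appears for local fields in \cite{Mo,HM}, and for finite fields in \cite{Bak}. The use of the trace form in \S\,\ref{descent} is the argument of Carayol and Serre \cite{Ca}. What we add is a global converse theorem over the ring $A\otimes\sE$. It includes the choice of block which makes $\sigma$ exist, and the control of poles by Fitting ideals.
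\end{context}

\begin{context}
{\it Plan of the article.}\;--- Section \ref{sec-E} constructs $M$, $\sE$ and $\sigma$. Section \ref{sec-FE} proves the functional equations with integral coefficients. Section \ref{sec-dJ} proves (a) and (b). Section \ref{sec-B} proves (c) and (d), and discusses the scope of the results.
\end{context}

\begin{context}
{\it A graphical summary.}\;--- The first arrow below is the descent to integral coefficients.
\[
\begin{tikzcd}[column sep=2.4em,row sep=2em]
(\sigma_\pi)_\pi\text{ over }\Qb\otimes\sE \arrow[r,"\S\,\ref{sheaf}"] & \sigma\text{ over }\sE \arrow[r,"\S\,\ref{U=V}"] & U_\xi(1)=V_\xi(1)\text{ in }A \arrow[d,"\S\,\ref{automorphy}"]\\
\sB\text{ finite flat} & \text{finite monodromy} \arrow[l,"\S\,\ref{B-finite}"'] & \text{eigenform over }A \arrow[l,"\S\,\ref{deJong}"']
\end{tikzcd}
\]
\end{context}

\begin{context}\label{notation}
{\it Notation and convention.}\;---

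{\it Curves.} $X$ is a smooth projective geometrically connected curve over $k$, with function field $F$ and ad\`ele ring $\A$. For a place $x$ we have the local field $F_x\supset O_x$, the number $q_x=q^{\deg x}$, an inertia group $I_x$ and a geometric Frobenius element $\Fr_x$. Uniformizers correspond to geometric Frobenius elements. We write $\Fr$ for the geometric Frobenius of $k$.

{\it Groups.} Let $n\geq2$ and $m=n-1$. Put $G=\GL_n$ and $G'=\GL_m$, the latter embedded by $h\mapsto\mathrm{diag}(h,1)$. Let $N,N'$ be the upper unitriangular subgroups, and let $w,w'$ be the antidiagonal permutation matrices. Let $P=G'N$ be the mirabolic subgroup. Put $K_x=G(O_x)$ and $K^{x_0}=\prod_{x\neq x_0}K_x$. Define $\deg h$ by $|\det h|=q^{-\deg h}$.

{\it The place $x_0$.} Choose a large integer $d_0$. By Weil's bounds $X$ has a place $x_0$ of degree $d_0$. By Zsigmondy's theorem there is a prime $r\neq\ell,p$ modulo which $q$ has order $md_0$. Let $k_0$ be the residue field at $x_0$ and $q_0=|k_0|$. Then $q_0$ has order $m$ modulo $r$.

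{\it Coefficients.} Fix an isomorphism $\Qb\simeq\C$. Let $\cO$ be the ring of integers of a finite extension of $\mathbb{Q}_\ell$ containing $q^{1/2}$, $\mu_p$ and $\mu_r$. A {\it coefficient ring} is a complete noetherian local $\cO$-algebra with finite residue field of characteristic $\ell$. Unadorned tensor products of $\cO$-modules are over $\cO$.

{\it Whittaker functions.} Fix a rational differential $\omega$ with a simple pole at $x_0$. It defines a character $\psi:\A/F\to\mu_p$, and hence generic characters of $N(\A)$ and $N'(\A)$. The character $\psi_{x_0}$ is trivial on the maximal ideal of $O_{x_0}$, but not on $O_{x_0}$.

Let $\cH_x$ be the spherical Hecke algebra over $\cO$. For an $\cO$-algebra $A$, a matrix $\alpha\in\GL_n(A)$ defines a homomorphism $\cH_x\to A$ through the normalized Satake isomorphism. It also defines a right $K_x$-invariant $\psi_x$-Whittaker function $W_{x,\alpha}:G(F_x)\to A$ with these eigenvalues. If $\mathrm{ord}_x\omega=0$, this function is given by Shintani's formula \cite{Sh}:
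\[
W_{x,\alpha}(\varpi_x^\lambda)=\delta^{1/2}(\varpi_x^\lambda)\,s_\lambda(\alpha)
\]
for dominant $\lambda$, and $0$ for other $\lambda$. Here $\delta$ is the modulus character and $s_\lambda$ is the Schur character. In general one translates this function on the left by a diagonal element of $P(F_x)$. In all cases $W_{x,\alpha}(b_x)=1$ for a diagonal $b_x\in P(F_x)$, with $b_x=1$ when $\mathrm{ord}_x\omega=0$.
\end{context}

\section{Hecke algebras of test forms}\label{sec-E}

\subsection*{Descent by symmetrizing forms}

\begin{context}\label{lemma-form}
{\sc Lemma} (compare \cite[Lem.\,3.8]{BK} and \cite[Sec.\,2]{Li}).\;--- {\it Let $\Lambda\subset\Lambda'$ be commutative rings. Let $\mathcal M$ be a $\Lambda'$-algebra with a basis $u_1,\dots,u_d$ and a linear form $\tau$. Let $\mathcal A\subset\mathcal M$ be a $\Lambda$-subalgebra containing the $u_i$. If $\tau(\mathcal A)\subset\Lambda$ and $\det(\tau(u_iu_j))\in\Lambda^\times$, then $\mathcal A=\bigoplus_i\Lambda u_i$.}

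{\it Proof.} If $u=\sum c_iu_i\in\mathcal A$, then $\sum_ic_i\tau(u_iu_j)\in\Lambda$ for all $j$. By Cramer's rule every $c_i$ lies in $\Lambda$. \qed
\end{context}

\begin{context}\label{descent}
{\sc Proposition} (compare \cite{Ca}).\;--- {\it Let $\sE$ be a reduced local finite flat $\cO$-algebra, and let $\Pi$ be a profinite group. For each $\cO$-homomorphism $\pi:\sE\to\Qb$, let $\sigma_\pi:\Pi\to\GL_d(\Qb)$ be a continuous representation. Assume that $(\tr\,\sigma_\pi(g))_\pi$ lies in $\sE\subset\prod_\pi\Qb$ for a dense set of $g$, and that one $\sigma_\pi$ has irreducible reduction. Then there is a continuous $\sigma:\Pi\to\GL_d(\sE)$ whose specializations are the $\sigma_\pi$.}

{\it Proof.} Put $\Lambda'=\prod_\pi\Qb$. Let $\mathcal A\subset M_d(\Lambda')$ be the $\sE$-span of the elements $(\sigma_\pi(g))_\pi$. As $\sE$ is closed in $\Lambda'$, the trace maps $\mathcal A$ into $\sE$.

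By Burnside's theorem there are $d^2$ elements of $\Pi$ whose images in the irreducible reduction form a basis of $M_d(\overline{\mathbb F}_\ell)$. Their Gram determinant for the trace form is nonzero in the residue field of $\sE$, so it is a unit of $\sE$. They therefore form a basis of $M_d(\Lambda')$ and, by \S\,\ref{lemma-form}, a basis of $\mathcal A$ over $\sE$.

It follows that $\mathcal A\otimes_\sE\overline{\mathbb F}_\ell\simeq M_d(\overline{\mathbb F}_\ell)$. Thus $\mathcal A$ is an Azumaya algebra over a complete local ring with finite residue field, so $\mathcal A\simeq M_d(\sE)$. The resulting $\sigma$ is continuous, because its coordinates are linear combinations of the functions $g\mapsto\tr\,\sigma(gg')$. It specializes to $\sigma_\pi$ by the Skolem--Noether theorem. \qed
\end{context}

\subsection*{A block of the Gelfand--Graev representation}

\begin{context}\label{block}
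{\it The idempotent $e$.}\;--- Fix a character $\theta$ of order $r$ of $\mathbb F_{q_0^m}^\times$. Let $\eta$ run through the characters of this group of $\ell$-power order. By the choice of $r$, the characters $\theta\eta$ are regular and pairwise non-conjugate.

They give distinct irreducible cuspidal characters $\chi_\eta$ of $G'(k_0)$. Each has degree $\prod_{i<m}(q_0^i-1)$ and occurs once in the Gelfand--Graev representation. By \cite{BM}, the sum $e=\sum_he(h)h$ of their central idempotents has coefficients in $\cO$. Orthogonality of characters gives
\begin{equation}\label{unit}
\sum_{u\in N'(k_0)}e(u)\psi(u)=\sum_\eta\frac{|N'(k_0)|\,\chi_\eta(1)}{|G'(k_0)|}=\frac{(q_0^m-1)_\ell}{q_0^m-1}\in\cO^\times .
\end{equation}
This is the value on our block of the symmetrizing form denoted $\tau^{\sE}$ in \cite{Li}.

Let $K'_{x_0}$ be the kernel of $G'(O_{x_0})\to G'(k_0)$; it is a pro-$p$ group. We let $e$ act on smooth functions by right translation, after averaging over $K'_{x_0}$. Let $e^*$ be the image of $e$ under $h\mapsto h^{-1}$.
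\end{context}

\begin{context}\label{test-vector}
{\sc Lemma.}\;--- {\it Let $A$ be a coefficient ring, let $\alpha\in\GL_n(A)$, and put $W_0=W_{x_0,\alpha}$. There is a $g_0\in P(F_{x_0})$ such that $(e\,g_0W_0)(1)\in A^\times$.}

{\it Proof.} We may replace $A$ by its residue field. The restriction of $W_0$ to $P(F_{x_0})$ is nonzero. Every nonzero subrepresentation of $\mathrm{Ind}_N^P\psi$ contains $\text{c-Ind}_N^P\psi$; see \cite[\S\,5]{BZ}, and \cite[III.1]{Vi} for characteristic $\ell$.

So some linear combination of $P(F_{x_0})$-translates of $W_0$ restricts to the function $f_0$ on $P(F_{x_0})$ which is supported on $N(F_{x_0})K'_{x_0}$ and is given by $f_0(uh)=\psi(u)$ for $u\in N(F_{x_0})$, $h\in K'_{x_0}$. The value $(ef_0)(1)$ is the number (\ref{unit}), which is nonzero. Hence one of the translates has the required property. \qed
\end{context}

\subsection*{The lattice $M$ and the algebra $\sE$}

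\begin{context}\label{Harder}
{\sc Theorem} \cite{Ha}, \cite[I.2.7--I.2.9]{MW}.\;--- {\it For $\GL_d$ and a given level, there is a subset of $\GL_d(F)\backslash\GL_d(\A)$, compact modulo the centre, which contains the support of every cuspidal function of this level with values in a $\Z[1/p]$-algebra.}

The references use complex coefficients. The proof shows that, outside such a set, a function of the given level agrees at each point with one of its proper constant terms. These constant terms are averages over finite sets of $p$-power order, so the proof applies to any $\Z[1/p]$-algebra.
\end{context}

\begin{context}\label{lattice}
{\it Definition of $M$.}\;--- Let $S$ be a finite set of places containing the zeros and poles of $\omega$; thus $x_0\in S$. Put $X_S=X\setminus S$. Let $K'=\prod K'_x$, where $K'_x=G'(O_x)$ for $x\notin S$, where $K'_{x_0}$ is as above, and where the other $K'_x$ are principal congruence subgroups. Fix a central element $a\in G'(\A)$ of positive degree, and put
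\[
\mathcal X=G'(F)\backslash G'(\A)/K',\qquad M=e^*C_c(\mathcal X/a^{\Z},\cO).
\]
The stabilizer $G'(F)\cap hK'h^{-1}$ of $h\in\mathcal X$ is finite and embeds in a conjugate of $K'_{x_0}$. Its order $s(h)$ is therefore a power of $p$. For a function $f$ on $\mathcal X$ with values in an $\cO$-algebra $A$, and for $\varphi\in M$, put
\[
\langle f,\varphi\rangle=\sum_{h\in\mathcal X}s(h)^{-1}f(h)\varphi(h)T^{\deg h}\in A[[T,T^{-1}]].
\]
This is the integral over $G'(F)\backslash G'(\A)$ for the measure giving $K'$ volume $1$.
\end{context}

\begin{context}\label{duality}
{\sc Lemma.}\;--- {\it
\begin{enumerate}[\normalfont(a)]
\item The elements of $M$ are cuspidal, and $M$ is free of finite rank over $\cO$.
\item If $ef=f$ and $\langle f,\varphi\rangle=0$ for all $\varphi\in M$, then $f=0$.
\end{enumerate}}

{\it Proof.} (a) A proper constant term, evaluated at a point, is a linear form which is invariant under the unipotent radical of a proper parabolic subgroup of $G'(F_{x_0})$. The intersection of this radical with $G'(O_{x_0})$ maps onto the unipotent radical of a proper parabolic subgroup of $G'(k_0)$. The $\chi_\eta$ are cuspidal, so the linear form kills the image of $e^*$. Now apply \S\,\ref{Harder}.

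(b) Let $\varphi_h$ be the characteristic function of $ha^\Z$. We have $\langle f,e^*\varphi_h\rangle=\langle f,\varphi_h\rangle$. The coefficient of $T^{\deg h}$ in this series is $s(h)^{-1}f(h)$. \qed
\end{context}

\begin{context}\label{Lafforgue}
{\sc Theorem} \cite[Thm.\,VI.9, Cor.\,VII.5]{Laf}.\;--- {\it Cuspidal automorphic representations of $\GL_d(\A)$ with central character of finite order correspond bijectively to irreducible $\Qb$-representations of rank $d$ of the Galois group of $F$, unramified almost everywhere, with determinant of finite order. The latter are pure of weight $0$. The bijection matches Satake parameters with Frobenius eigenvalues. At every place it matches $L$- and $\varepsilon$-factors and is compatible with the local Langlands correspondence.}
\end{context}

\begin{context}\label{sheaf}
{\it The algebra $\sE$ and the sheaf $\sigma$.}\;--- The spherical Hecke algebras of $G'$ at the places $x\notin S$ generate a finite flat subalgebra of $\mathrm{End}_\cO(M)$. It is reduced, because $\C\otimes M$ is a sum of subspaces of cuspidal representations. It is a product of local rings.

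{\it From now on $\sE$ denotes one of these local factors, and $M_\sE$ the corresponding summand of $M$.} The homomorphisms $\sE\to\Qb$ correspond to the cuspidal representations $\pi$ occurring in $\C\otimes M_\sE$. Let $\sigma_\pi$ be the Galois representation of $\pi$, twisted by the character $\Fr\mapsto q^{-1/2}$.

\smallskip
{\sc Proposition.}\;--- {\it There is a lisse sheaf $\sigma$ of free $\sE$-modules of rank $m$ on $X_S$ whose specializations are the $\sigma_\pi$. Modulo the maximal ideal of $\sE$, the group $I_{x_0}$ acts on $\sigma$ through a sum of characters of order $r$.}

{\it Proof.} The representation $\pi_{x_0}$ contains the contragredient of some $\chi_\eta$, so it is supercuspidal of depth zero. Its parameter, restricted to $I_{x_0}$, is the sum of the $m$ Frobenius conjugates of the tame character attached to $(\theta\eta)^{-1}$ \cite{BH}.

Modulo $\ell$ these conjugates have order $r$, are distinct, and are permuted transitively by Frobenius. So $\sigma_\pi$ has irreducible reduction. The traces of the elements $\Fr_x$, $x\notin S$, are given by elements of $\sE$. Now apply Chebotarev's theorem and \S\,\ref{descent}. \qed
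\end{context}

\section{Functional equations with integral coefficients}\label{sec-FE}

In this section $A$ is a {\it finite} coefficient ring and $\rho:\pi_1(X)\to\GL_n(A)$ is continuous. Put $W=\prod_xW_{x,\rho(\Fr_x)}$.

\subsection*{The automorphic side}

\begin{context}\label{Fourier}
{\it Two Fourier series.}\;--- For a linear combination $\xi$ of right translates of $W$, put $\widetilde\xi(g)=\xi(w\,{}^tg^{-1})$. This is a $\psi^{-1}$-Whittaker function. Define
\[
U_\xi(g)=\sum_{\gamma\in N'(F)\backslash G'(F)}\xi(\gamma g),\qquad V_\xi(g)=U_{\widetilde\xi}({}^tg^{-1}).
\]
These sums are finite. Indeed, on the support of $\xi|_{G'(\A)}$ the valuations of the diagonal Iwasawa coordinates are bounded below at each place, and by $0$ at almost every place. So in each degree this support is compact modulo $N'(\A)$, and hence modulo $N'(F)$. It is empty in sufficiently negative degree. The same holds for $\widetilde\xi$ and for translates.

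Both $U_\xi$ and $V_\xi$ commute with right translation of $\xi$. The function $U_\xi$ is left invariant under $P(F)$, and $V_\xi$ is left invariant under ${}^tP(F)$. Both are invariant under the centre $F^\times$, because $\det\rho$ is trivial on principal divisors. The usual Fourier inversion along the columns of $N$ involves only characters of $p$-groups, and gives
\begin{equation}\label{inversion}
\int_{N(F)\backslash N(\A)}U_\xi(ug)\psi(u)^{-1}\,du=\xi(g).
\end{equation}
\end{context}

\begin{context}\label{unfolding}
{\it Unfolding.}\;--- Fix $g\in G(\A)$ and put $\xi=e\,(gW)$. Choose $S$ and $K'$ as in \S\,\ref{lattice}, such that $g_x\in K_x$ for $x\notin S$ and such that $K'$ fixes $\xi$. Then $\xi=\xi_S\prod_{x\notin S}W_{x,\rho(\Fr_x)}$. Fix $\sE$ and $\sigma$ as in \S\,\ref{sheaf}, and put
\[
B=A\otimes\sE,\qquad\cV=\rho\otimes\sigma .
\]
Thus $\cV$ is a lisse sheaf of free modules over the finite ring $B$ on $X_S$.

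For $\varphi\in M_\sE$ put $W_\varphi(h)=\int_{N'(F)\backslash N'(\A)}\varphi(uh)\psi(u)\,du$ and $\widetilde W_\varphi(h)=W_\varphi(w'\,{}^th^{-1})$. These functions take values in $\cO$. With $F_S=\prod_{x\in S}F_x$, define
\[
Z(\varphi)=\int_{N'(F_S)\backslash G'(F_S)}\xi_SW_\varphi\,T^{\deg h}dh,\qquad
\widetilde Z(\varphi)=\int_{N'(F_S)\backslash G'(F_S)}\widetilde\xi_S\widetilde W_\varphi\,T^{-\deg h}dh.
\]
In each degree these integrals are finite sums weighted by powers of $p$. So $Z$ and $\widetilde Z$ are Laurent series, in $T$ and in $T^{-1}$ respectively, with coefficients in the $B$-module $\Hom_\cO(M_\sE,A)$.

For a lisse sheaf $\mathcal F$ of free $B$-modules on $X_S$, put
\[
L(\mathcal F,T)=\prod_{x\notin S}\det(1-T^{\deg x}\Fr_x\mid\mathcal F)^{-1}.
\]

\smallskip
{\sc Lemma.}\;--- {\it As linear forms on $M_\sE$, we have}
\begin{equation}\label{unfold}
\langle U_\xi,-\rangle=L(\cV,T)\,Z,\qquad\langle V_\xi,-\rangle=L(\cV^\vee(1),T^{-1})\,\widetilde Z.
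\end{equation}

{\it Proof.} Unfolding gives $\langle U_\xi,\varphi\rangle=\int_{N'(\A)\backslash G'(\A)}\xi W_\varphi T^{\deg h}dh$. In each degree this is a rearrangement of a finite sum with weights in $\Z[1/p]$.

For $x\notin S$ let $W'_x$ be the $\sE$-valued spherical $\psi^{-1}$-Whittaker function on $G'(F_x)$ with parameter $q_x^{1/2}\sigma(\Fr_x)$. Then
\[
W_\varphi(h_Sh^S)=W_{y\varphi}(h_S),\qquad\text{where }y=\prod_{x\notin S}W'_x(h_x)\in\sE.
\]
It suffices to check this on complex eigenforms, where it is Shintani's formula. By Cauchy's identity the integral at a place $x\notin S$ is
\[
\sum_\lambda s_\lambda(\rho(\Fr_x))\,s_\lambda(\sigma(\Fr_x))\,T^{|\lambda|\deg x}=\det(1-T^{\deg x}\Fr_x\mid\cV)^{-1},
\]
where $\lambda$ runs through the partitions with at most $m$ parts. This proves the first formula.

For the second, substitute ${}^th^{-1}$ for $h$. The Whittaker function of $\varphi({}^th^{-1})$ is $\widetilde W_\varphi$, and outside $S$ the Satake parameters are inverted. \qed
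\end{context}

\subsection*{Local factors in families}

\begin{context}\label{constants}
{\sc Theorem} (product formula).\;--- {\it Let $\Lambda$ be $\Qb$ or a finite coefficient ring, and let $\mathcal F$ be a lisse sheaf of free $\Lambda$-modules on $X_S$. There are local constants $\varepsilon_0(\mathcal F_x)$, which are units of a faithfully flat extension of $\Lambda$, such that
\[
\det(-\Fr\mid R\Gamma_c(\XS,\mathcal F))^{-1}=\prod_{x\in S}\varepsilon_0(\mathcal F_x).
\]
For every free unramified local representation $\mathcal G$ they satisfy
\[
\varepsilon_0(\mathcal G\otimes\mathcal F_x)=\varepsilon_0(\mathcal F_x)^{\mathrm{rk}\,\mathcal G}\,\det(\Fr_x\mid\mathcal G)^{\mathrm{sw}_x\mathcal F+(1+\mathrm{ord}_x\omega)\mathrm{rk}\,\mathcal F}.
\]
Over $\Qb$, the usual local constant is $\varepsilon_0(\mathcal F_x)\det(-\Fr_x\mid\mathcal F^{I_x})^{-1}$.}

Here the constants are taken with respect to $\psi_x$ and its self-dual measure, and $\mathrm{sw}$ is the Swan conductor. Over $\Qb$ the theorem is due to Deligne \cite{De1} and Laumon \cite{Lau}. Over finite local rings it is due to Yasuda \cite{Y1,Y2}.
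\end{context}

\begin{context}\label{universal}
{\it The factor $\Gamma$ and the ideal $J$.}\;--- Let $\cR$ be the coordinate ring of $\prod_{x\in S}\GL_n$ over $\cO$, with universal matrices $\alpha_x$. The function $\xi_S$ and the series $Z,\widetilde Z$ are defined over $\cR$ by the same formulas as above. We recover those of \S\,\ref{unfolding} by specializing $\alpha_x$ to $\rho(\Fr_x)$.

Call a Laurent polynomial in $T$ {\it admissible} if its highest and lowest coefficients are units. A {\it rational function} will mean a fraction with admissible denominator. It has an expansion in $T$ and an expansion in $T^{-1}$, and each expansion determines it. These notions are preserved by specialization.

For $x\in S$, let $P_x$ be the kernel of $I_x\to\Z_\ell(1)$, and let $\tau_x$ generate the quotient. The complex $R\Gamma(I_x,\sigma)$ is represented by
\[
C_x=[\,\sigma^{P_x}\xrightarrow{\ \tau_x-1\ }\sigma^{P_x}\,].
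\]
Frobenius acts by $\Fr_x$ in degree $0$, and by $\Fr_x(1+\tau_x+\dots+\tau_x^{q_x-1})$ in degree $1$. Since $P_x$ has pro-order prime to $\ell$, the terms are free and commute with base change. The determinant of an endomorphism of such a complex means its determinant in degree $0$ divided by that in degree $1$.

By \S\,\ref{sheaf}, the reduction of $\sigma$ has no invariants or coinvariants under $I_{x_0}$. So $R\Gamma_c(\XS,\sigma)$ is a free $\sE$-module placed in degree $1$. Put
\[
\varepsilon(\sigma)=\det(-\Fr\mid H^1_c(\XS,\sigma))\in\sE^\times,\qquad D_x=\mathrm{sw}_x\sigma+m(1+\mathrm{ord}_x\omega).
\]
The Swan conductor is the same for all specializations of $\sigma$, since wild inertia is pro-$p$ and $\sE$ is local. Define, over $\sE\otimes\cR$,
\begin{align*}
\varepsilon(T)&=\varepsilon(\sigma)^n\prod_{x\in S}\bigl(T^{n\deg x}\det\alpha_x\bigr)^{D_x},\\
\Gamma(T)&=\varepsilon(T)\prod_{x\in S}\det\bigl(1-T^{-\deg x}(\alpha_x\otimes\Fr_x)^{-1}\bigm|\cR^n\otimes C_x\bigr).
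\end{align*}

Finally, let $Q_x$ be the module of $I_x$-coinvariants of $(\cR^n\otimes\sigma)^\vee$, where $I_x$ acts trivially on $\cR^n$. Let $J_x\subset(\sE\otimes\cR)[T^{\pm1}]$ be the zeroth Fitting ideal of
\[
\mathrm{coker}\bigl(1-T^{\deg x}\,{}^t(\alpha_x\otimes\Fr_x):Q_x[T^{\pm1}]\to Q_x[T^{\pm1}]\bigr),
\]
and put $J=\prod_{x\in S}J_x$.

The formation of $J$ commutes with base change. Over a field, $J_x$ is generated by the inverse of the local $L$-factor. The ideal $J_x$ contains the admissible polynomial $\det(1-T^{\deg x}\alpha_x\otimes\sigma(\Fr_x))$, because $Q_x$ is a quotient of $(\cR^n\otimes\sigma)^\vee$.
\end{context}

\begin{context}\label{local}
{\sc Proposition.}\;--- {\it Over $\cR$, and hence over $A$:
\begin{enumerate}[\normalfont(a)]
\item $jZ$ is a Laurent polynomial for every $j\in J$;
\item $Z$ and $\widetilde Z$ are expansions of rational functions, and $\widetilde Z=\Gamma Z$.
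\end{enumerate}}

{\it Proof.} The module $\Hom_\cO(M_\sE,\cR)$ is torsion-free over $\cO$. We may therefore extend scalars to $\C$ and treat the finitely many representations $\pi$ one at a time.

Consider a complex point $(\alpha_x)$ of $\cR$ at which the unramified principal series $\Pi_x$ with parameters $\alpha_x$ are all irreducible. Such points form a dense open set. At such a point, $Z(\varphi)$ is a finite sum of products of local Rankin--Selberg integrals for $\Pi_x\times\pi_x$, with $T=q^{1/2-s}$. By \cite[Thm.\,2.7]{JPSS}:
\begin{itemize}
\item $Z(\varphi)/\prod_{x\in S}L(s,\Pi_x\times\pi_x)$ is a Laurent polynomial;
\item $\widetilde Z(\varphi)=Z(\varphi)\prod_{x\in S}\gamma(s,\Pi_x\times\pi_x,\psi_x)$.
\end{itemize}
The signs in the local functional equations are values at $-1$ of the central characters of the $\pi_x$, and their product over $S$ is $1$.

By multiplicativity \cite[Thms.\,3.1, 9.5]{JPSS} and \S\,\ref{Lafforgue}, these $L$- and $\gamma$-factors are those of the local Galois representation $\mathcal F_x=\alpha_x\otimes\sigma_\pi$. So $jZ$ is a Laurent polynomial at each of our points. A dense open subset of an irreducible complex variety is not a countable union of proper closed subsets. Hence only finitely many coefficients of $jZ$ are nonzero, which proves (a).

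In particular $Z$ is rational. The same argument for the dual representations shows that $\widetilde Z$ is rational.

It remains to identify the product of the $\gamma$-factors. We have
\[
H^0(I_x,\mathcal F_x)=\mathcal F_x^{I_x},\qquad H^1(I_x,\mathcal F_x)^\vee=\mathcal F_x^\vee(1)^{I_x}.
\]
Put $d=\deg x$, and let $T^d$ also denote the unramified character $\Fr_x\mapsto T^d$. The last assertion of \S\,\ref{constants} shows that the $\gamma$-factor at $x$ is
\[
\varepsilon_0(T^d\otimes\mathcal F_x)\,\frac{\det(1-T^{-d}\Fr_x^{-1}\mid H^0(I_x,\mathcal F_x))}{\det(1-T^{-d}\Fr_x^{-1}\mid H^1(I_x,\mathcal F_x))}.
\]
The two formulas of \S\,\ref{constants}, applied to $\sigma_\pi$, give $\prod_{x\in S}\varepsilon_0(T^{\deg x}\otimes\mathcal F_x)=\varepsilon(T)$. So $\widetilde Z=\Gamma Z$ at each of our points. After clearing denominators, the identity holds over $\cR$ by density. \qed
\end{context}

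\subsection*{The Galois side and the comparison}

\begin{context}\label{global}
{\sc Proposition.}\;--- {\it Specialize $\Gamma$ and $J$ to $B$. Then $L(\cV,T)$ and $L(\cV^\vee(1),T)$ are polynomials, and
\begin{enumerate}[\normalfont(a)]
\item $L(\cV,T)\in J\cdot B[T^{\pm1}]$;
\item $L(\cV,T)=\Gamma(T)\,L(\cV^\vee(1),T^{-1})$.
\end{enumerate}}

{\it Proof.} We work over each local factor of $B$. As $\rho$ is unramified, the reductions of $\cV$ and $\cV^\vee$ have no invariants under $I_{x_0}$. Since $X_S$ is affine, the perfect complexes $R\Gamma_c$ and $R\Gamma$ of $\cV$ and of $\cV^\vee(1)$ on $\XS$ are free modules placed in degree $1$.

The trace formula for torsion coefficients \cite[Fonctions $L$ mod $\ell^n$]{De2} gives
\[
L(\cV,T)=\det(1-T\Fr\mid H^1_c(\XS,\cV)),
\]
and likewise for $\cV^\vee(1)$. For $\mathcal F=\cV$ or $\cV^\vee(1)$ we have the Frobenius-equivariant triangle
\begin{equation}\label{triangle}
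R\Gamma_c(\XS,\mathcal F)\longrightarrow R\Gamma(\XS,\mathcal F)\longrightarrow\bigoplus_{\bar x\in S(\overline k)}R\Gamma(I_{\bar x},\mathcal F).
\end{equation}

(a) Take $\mathcal F=\cV^\vee(1)$. Poincar\'e duality and the vanishing of $H^2_c$ give a surjection
\[
H^1_c(\XS,\cV)^\vee=H^1(\XS,\cV^\vee(1))\twoheadrightarrow\bigoplus_{\bar x}H^1(I_{\bar x},\cV^\vee(1))=\bigoplus_{\bar x}(\cV^\vee)_{I_{\bar x}}.
\]
Extend scalars to $B[T^{\pm1}]$, and take the cokernel of $1-T\Fr^{-1}$ on both sides. On the left, $\Fr^{-1}$ is the transpose of the Frobenius on $H^1_c(\XS,\cV)$. So the Fitting ideal of the left cokernel is generated by $L(\cV,T)$.

On the right, the summands above $x$ form the module induced from the subgroup generated by $\Fr^{\deg x}$. Their cokernel is thus the specialization of the module which defines $J_x$. Fitting ideals are multiplicative in direct sums, and increase under surjections. This proves (a).

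(b) The rank of $H^1_c(\XS,\cV)$ is $n\sum_{x\in S}D_x\deg x$, by the Grothendieck--Ogg--Shafarevich formula. Apply \S\,\ref{constants} over $B$ to $\cV$ and to $B\otimes_\sE\sigma$. We obtain $\det(-T\Fr\mid H^1_c(\XS,\cV))=\varepsilon(T)$, and hence
\[
L(\cV,T)=\varepsilon(T)\det(1-T^{-1}\Fr^{-1}\mid H^1_c(\XS,\cV)).
\]
The triangle (\ref{triangle}) is a triangle of complexes of $B[\Fr^{\pm1}]$-modules. So the determinant of $1-T^{-1}\Fr^{-1}$ is multiplicative along it. Taking $\mathcal F=\cV$, we find
\[
L(\cV,T)=\Gamma(T)\det(1-T^{-1}\Fr^{-1}\mid H^1(\XS,\cV)).
\]
By Poincar\'e duality the last determinant is $L(\cV^\vee(1),T^{-1})$. \qed
\end{context}

\begin{context}\label{U=V}
{\sc Theorem.}\;--- {\it For every $g\in G(\A)$, the function $\xi=e\,(gW)$ satisfies $U_\xi(1)=V_\xi(1)$.}

{\it Proof.} By \S\,\ref{local}(a) and \S\,\ref{global}(a), $L(\cV,T)Z$ is a Laurent polynomial. By parts (b) of the same propositions, we have an equality of rational functions
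\[
L(\cV,T)\,Z=L(\cV^\vee(1),T^{-1})\,\Gamma Z=L(\cV^\vee(1),T^{-1})\,\widetilde Z .
\]
A Laurent polynomial has the same expansion in $T$ as in $T^{-1}$. So (\ref{unfold}) gives $\langle U_\xi-V_\xi,\varphi\rangle=0$ for all $\varphi\in M_\sE$. This holds for each local factor $\sE$, and hence for all $\varphi\in M$.

The restriction of $U_\xi-V_\xi$ to $G'(\A)$ is a function on $\mathcal X$ fixed by $e$. It vanishes by \S\,\ref{duality}(b). \qed
\end{context}

\section{Automorphy and finiteness of monodromy}\label{sec-dJ}

\subsection*{The eigenform}

\begin{context}\label{automorphy}
{\sc Theorem.}\;--- {\it Statement \S\,\ref{results}(a) is true.}

{\it Proof.} The sums defining $U_\xi$ and $V_\xi$ are finite over any coefficient ring $A$. Applying \S\,\ref{U=V} to the finite quotients of $A$, we see that it holds over $A$ as well.

Take $g_0$ as in \S\,\ref{test-vector} for $\alpha=\rho(\Fr_{x_0})$, and put $\xi=e\,(g_0W)$. Let $K_0\subsetneq K_{x_0}$ be a principal congruence subgroup fixing $\xi$. Put $\Omega=K_0\times G(\A^{x_0})$, where $\A^{x_0}$ is the ring of ad\`eles away from $x_0$. By \S\,\ref{U=V}, the functions $U_\xi$ and $V_\xi$ agree on $\Omega$.

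Write an element of $G(F)\cap\Omega$ in blocks of sizes $m$ and $1$. Its corner entry $z$ is a unit at $x_0$, and
\[
\begin{pmatrix}h&u\\v&z\end{pmatrix}=\begin{pmatrix}h-uz^{-1}v&u\\0&z\end{pmatrix}\begin{pmatrix}1&0\\z^{-1}v&1\end{pmatrix}.
\]
Both factors lie in $\Omega$. The first lies in $F^\times P(F)$, so it preserves $U_\xi$. The second lies in ${}^tP(F)$, so it preserves $V_\xi$. Hence $U_\xi|_\Omega$ is left invariant under $G(F)\cap\Omega$.

Since $G(F)$ is dense in $G(F_{x_0})$, we have $G(\A)=G(F)\Omega$. We may therefore define
\[
f(\gamma g)=U_\xi(g)\qquad(\gamma\in G(F),\ g\in\Omega).
\]
This function has level $K_0K^{x_0}$, and has the same Hecke eigenvalues as $W$ away from $x_0$.

Finally, let $b=(b_x)_{x\neq x_0}\in\Omega$. Then $\xi(b)$ is a unit by \S\,\ref{test-vector}. We have $N(\A)=N(F)(N(\A)\cap\Omega)$, so (\ref{inversion}) expresses $\xi(b)$ as a linear combination of values of $f$. One of these values is a unit. \qed
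\end{context}

\subsection*{Proof of de Jong's conjecture}

\begin{context}\label{algebraic}
{\sc Lemma.}\;--- {\it Let $\Lambda$ be an algebraically closed field containing the residue field $\kappa$ of $\cO$. Let $f\neq0$ be a $\Lambda$-valued function on $G(F)\backslash G(\A)/K_0K^{x_0}$ which is a Hecke eigenfunction away from $x_0$. Then there are a decomposition $n=\sum n_i$, elements $c_i\in\Lambda^\times$ and a finite subfield $\kappa'\subset\Lambda$ with the following property. For every $x\neq x_0$, the Satake parameters of $f$ form a multiset $\bigcup_ic_i^{\deg x}\Sigma_{i,x}$, where $\Sigma_{i,x}$ is the multiset of roots of a monic polynomial of degree $n_i$ over $\kappa'$.}

{\it Proof.} Choose a standard parabolic subgroup which is minimal among those, $G$ included, along which the constant term of $f$ is nonzero. Let $L=\prod\GL_{n_i}$ be its Levi subgroup. Normalize this constant term, translate it on the right at $x_0$, and restrict it to $L(\A)$. By the Iwasawa decomposition we obtain in this way a nonzero cuspidal function $f_L$ on $L(F)\backslash L(\A)$, spherical away from $x_0$.

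The algebra $\cH_x$ acts on $f_L$ through its Satake embedding in the Hecke algebra $\cH^L_x$ of $L$, with the same eigenvalues as on $f$. The same is true for every element of the module generated by $f_L$ over $\Lambda\otimes\cH^L$, where $\cH^L=\bigotimes_{x\neq x_0}\cH^L_x$.

Fix $x_1\neq x_0$. Let $a_i$ be a uniformizer at $x_1$, placed in the centre of $\GL_{n_i}$. Since $\cH^L_{x_1}$ is finite over $\cH_{x_1}$, our module contains a common eigenvector $f'$ of the $a_i$. Choose $c_i\in\Lambda^\times$ such that the function
\[
f''(l)=f'(l)\prod_ic_i^{-\deg l_i}
\]
is invariant under all the $a_i$.

By \S\,\ref{Harder}, the $\kappa$-valued cuspidal functions of this level which are invariant under the $a_i$ form a finite-dimensional space $\mathcal C$, and $f''\in\Lambda\otimes_\kappa\mathcal C$. The algebra $\cH^L$ acts on $\mathcal C$ through a finite ring. So the module generated by $f''$ contains an eigenvector of $\cH^L$ whose eigenvalues all lie in one finite field $\kappa'$. Undoing the twist multiplies its Satake parameters in the $i$-th block by $c_i^{\deg x}$. This gives the assertion. \qed
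\end{context}

\begin{context}\label{projective}
{\sc Proposition.}\;--- {\it For every continuous $\rho:\pi_1(X)\to\GL_n(\kappa[[t]])$, the group $\rho(\pi_1(\overline X))$ is finite.}

{\it Proof.} We may add a trivial summand to have $n\geq2$. We may enlarge $\kappa$ and $\cO$ so that $\kappa$ is the residue field of $\cO$. Apply \S\,\ref{automorphy} with $A=\kappa[[t]]$, and then \S\,\ref{algebraic} with $\Lambda$ an algebraic closure of $\kappa((t))$.

The eigenvalues of $\rho$ have absolute value $1$. So the $c_i$ are units of a finite extension of $\kappa((t))$, and $d\mapsto c_i^d$ extends continuously to $\widehat\Z$.

There are finitely many possible tuples $(\Sigma_i)$. Consider the elements $g\in\pi_1(X)$ for which the eigenvalues of $\rho(g)$ are $\bigcup_ic_i^{\deg g}\Sigma_i$ for one of these tuples. They form a closed set, stable under conjugation and containing every $\Fr_x$ with $x\neq x_0$. By Chebotarev's theorem this set is all of $\pi_1(X)$.

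Hence only finitely many characteristic polynomials occur on $\pi_1(\overline X)$. By continuity, some open subgroup $H$ of $\pi_1(\overline X)$ acts by unipotent matrices. By Kolchin's theorem $\rho(H)$ is nilpotent, and its exponent divides $\ell^n$. It is topologically finitely generated, because $\pi_1(\overline X)$ is. A finitely generated nilpotent group of finite exponent is finite, so $\rho(H)$ is finite. \qed
\end{context}

\begin{context}\label{deJong}
{\sc Theorem.}\;--- {\it De Jong's conjecture holds for all $n$ and all $\ell\neq p$.}

{\it Proof.} The reduction to \S\,\ref{projective} is due to de Jong; we recall it. The image of $\rho$ is compact, so we may assume that it lies in $\GL_n(\kappa[[t]])$. The assertion is unchanged by a finite extension of $k$ and by a finite \'etale cover. Since $Y$ is normal, it is also unchanged by passing to a dense open subset. So we may assume that $Y$ is smooth and affine, and that the image of $\rho$ is pro-$\ell$.

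Suppose that $\dim Y>1$. The maximal elementary abelian $\ell$-cover of $\overline Y$ is finite. By Bertini's theorem \cite[Thm.\,6.3]{Jo}, there is a smooth curve $C\subset Y$, defined after a finite extension of $k$, over which this cover remains geometrically irreducible. By the Frattini argument, $\pi_1(\overline C)$ surjects onto the maximal pro-$\ell$ quotient of $\pi_1(\overline Y)$. So we may replace $Y$ by $C$.

Now let $Y$ be a curve. The image of each inertia group at infinity is pro-$\ell$, hence tame. It is topologically generated by an element $\tau$ which is conjugate to $\tau^{q'}$, where $q'>1$ is a power of $q$. So some power of $\tau$ is unipotent. As the coefficients have characteristic $\ell$, the element $\tau$ has finite order.

Choose an open normal subgroup of the image of $\rho$ which meets these finitely many finite groups trivially. On the corresponding cover, $\rho$ extends to the smooth compactification, and \S\,\ref{projective} applies. \qed
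\end{context}

\section{Frobenius-fixed deformations and further discussions}\label{sec-B}

\subsection*{The algebra $\sB$}

\begin{context}
{\it Definition of $\sB$.}\;--- Let $Y$ and $\overline\rho$ be as in \S\,\ref{results}(c), where $\kappa$ is the residue field of $\cO$. Fix a lift $\phi\in\pi_1(Y)$ of $\Fr$. Let $\overline R$ be the universal deformation ring over $\cO$ of $\overline\rho|_{\pi_1(\overline Y)}$ \cite{Ma}. It is topologically generated by traces \cite{Ca}.

Conjugation by $\phi$ induces an automorphism $\phi^*$ of $\overline R$. In analogy with the algebra $\sB_{G^\vee}$ of \cite{Li}, put
\[
\sB=\overline R/(\phi^*z-z:z\in\overline R).
\]
A point of $\sB$ is a deformation which is isomorphic to its conjugate by $\phi$. We have $\pi_1(Y)=\pi_1(\overline Y)\rtimes\widehat\Z$. So the choice of an intertwining matrix lifting $\overline\rho(\phi)$ extends such a deformation to $\pi_1(Y)$. By Schur's lemma this matrix is unique up to a scalar.
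\end{context}

\begin{context}\label{B-finite}
{\sc Theorem.}\;--- {\it Statement \S\,\ref{results}(c) is true.}

{\it Proof.} We first show that $\overline R$ is a power series ring. The obstructions inject into $H^2(\overline Y,\ad\,\overline\rho)$, which vanishes if $Y$ is affine.

If $Y$ is projective, the trace map $H^2(\overline Y,\ad\,\overline\rho)\to H^2(\overline Y,\kappa)$ is an isomorphism, since it is dual to the inclusion of the scalars in $H^0$. The trace of an obstruction is the obstruction to lifting the determinant. This vanishes, because the pro-$\ell$ abelianization of $\pi_1(\overline Y)$ is torsion-free.

Thus $\overline R=\cO[[z_1,\dots,z_d]]$, and $\sB$ is defined by the $d$ equations $\phi^*z_i=z_i$.

If $\kappa\otimes\sB$ were not artinian, there would be a finite homomorphism $\sB\to\kappa'[[t]]$, with $\kappa'$ a finite field. It would give a representation of $\pi_1(Y)$ over $\kappa'[[t]]$. By \S\,\ref{deJong} the geometric image would be finite, so its traces would lie in $\kappa'$. Then $\sB$ would map into $\kappa'$, a contradiction.

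So a uniformizer of $\cO$ and the $d$ equations form a system of parameters of the regular ring $\overline R$. Hence $\sB$ is a finite flat complete intersection.

In particular $\overline\rho$ has a lift to characteristic zero. Rescaling the image of $\phi$, we may assume that its determinant is a root of unity. The determinant of the lift then has finite order by class field theory, and \S\,\ref{Lafforgue} applies. \qed
\end{context}

\subsection*{Comparison with the Hecke algebra}

\begin{context}\label{R=T}
Suppose that $Y=X$. Let $\lambda\in\cO^\times$ be the Teichm\"uller lift of $\det\overline\rho(\phi)$. Let $R$ be the universal ring for deformations $\rho$ of $\overline\rho$ with $\det\rho(\phi)=\lambda$. Let $a_\phi$ be an id\`ele corresponding to $\phi$ by class field theory.

Let $\mathcal S$ be the lattice of everywhere unramified $\cO$-valued cusp forms on $G(\A)$ on which $a_\phi$ acts by $\lambda$. Let $\mathbb T$ and $\mathcal S_{\overline\rho}$ be the localizations, at the eigenvalues of $\overline\rho$, of its Hecke algebra and of $\mathcal S$.

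\smallskip
{\sc Theorem.}\;--- {\it We have $R\simeq\mathbb T$. This ring is a finite flat complete intersection over $\cO$, and $\mathcal S_{\overline\rho}$ is free of rank one over it.}

{\it Proof.} Let $y$ be an intertwining matrix over $\sB$. Then
\[
R=\sB[[z]]/\bigl((1+z)^n\det y-\lambda\bigr).
\]
By Weierstrass preparation and \S\,\ref{B-finite}, $R$ is a finite flat complete intersection.

Let $\rho$ be a $\Qb$-point of $R$. The sheaf $\ad\,\rho$ is pure of weight $0$ by \S\,\ref{Lafforgue}. So $H^1(\overline X,\ad\,\rho)$ has no Frobenius invariants \cite{De3}. The only first-order deformations of $\rho$ are thus twists by characters of $\widehat\Z$, and these are excluded by the determinant condition. Hence $R$ is reduced.

By \S\,\ref{Lafforgue}, every $\Qb$-point of $R$ comes from an eigenform in $\Qb\otimes\mathcal S_{\overline\rho}$; in particular $\mathbb T\neq0$. Proposition \S\,\ref{descent} gives a homomorphism $R\to\mathbb T$. It is surjective, since the Hecke operators are coefficients of characteristic polynomials up to units. It is injective, since $R$ is flat and reduced and all its $\Qb$-points factor through $\mathbb T$.

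Let $W$ be the $\mathbb T$-valued Whittaker function of the universal representation, and put $b=(b_x)_x$. At each $\Qb$-point of $\mathbb T$, the function $U_W$ is the Fourier expansion of the corresponding cusp form. So $\mu\mapsto\mu\circ U_W$ defines a $\mathbb T$-linear map
\[
\Hom_\cO(\mathbb T,\cO)\longrightarrow\mathcal S_{\overline\rho}.
\]
In the other direction, send $\varphi$ to the linear form which maps $u\in\mathbb T$ to the $\psi$-Whittaker coefficient of $u\varphi$ at $b$. This form takes values in $\cO$.

The two maps are mutually inverse over $\Qb$, by (\ref{inversion}) and multiplicity one. So they are mutually inverse over $\cO$. A finite flat local complete intersection is Gorenstein, so $\Hom_\cO(\mathbb T,\cO)\simeq\mathbb T$. \qed
\end{context}

\begin{context}
{\it On the scope of the results.}\;--- The hypothesis $\ell\neq p$ is necessary in \S\,\ref{deJong}. For example, the $t$-adic Tate module of the Carlitz module is a character $\pi_1(\mathbb G_m)\to k[[t]]^\times$ with infinite geometric image.

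Theorem \S\,\ref{automorphy} allows an auxiliary level at $x_0$, and does not assert that $f$ is cuspidal. We have obtained cusp forms of level one only under the irreducibility hypothesis of \S\,\ref{R=T}. We have not treated the analogue of \S\,\ref{automorphy} for ramified representations over a general coefficient ring. Neither refinement is needed for de Jong's conjecture.
\end{context}

\end{document}
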